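\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=31mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cO}{\mathcal O}
\newcommand{\cEnd}{\operatorname{{\mathcal{E}}nd}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\can}{\nabla_{\mathrm{can}}}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
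\newcommand{\cB}{\mathscr B}
\newcommand{\cE}{\mathscr E}
\newcommand{\cH}{\mathscr H}
\newcommand{\cL}{\mathscr L}
\newcommand{\cM}{\mathscr M}
\newcommand{\cT}{\mathscr T}
\newcommand{\cX}{\mathscr X}
\newcommand{\cY}{\mathscr Y}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\MdR}{M_{\mathrm{dR}}}
\newcommand{\MB}{M_{\mathrm B}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title[Rigidity and strong semistability]{Rigidity of unitary representations and strong semistability mod $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety. We determine when, for each $r$, there is a Zariski dense set of reductions of $X$ on which every semistable sheaf of rank at most $r$ is strongly semistable. This happens if and only if the Lie irreducible special unitary representations of the finite index subgroups of $\pi_1(X)$ are rigid. In particular, Miyaoka's problem has a positive answer for all semistable sheaves on such varieties, which include the irreducible compact locally symmetric varieties of higher rank. The main step shows that a positive-dimensional Lie irreducible component of the moduli space of unitary flat bundles contains, in every large characteristic, a bundle that is not strongly semistable.
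\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,H)$ be a smooth polarized complex projective variety of dimension $d\ge1$. Semistability will mean slope $H$-semistability unless we say otherwise. Choose a smooth projective model $(\cX,\cH)\to S=\Spec R$ over a finitely generated subring $R\subset\bC$, and for a closed point $s\in S$ write $X_s$ for the geometric fiber. A sheaf on $X_s$ is \emph{strongly semistable} if all its Frobenius pullbacks are semistable.

Miyaoka asked whether a semistable bundle on $X$ has strongly semistable reduction at a Zariski dense set of points of $S$. He posed the problem for curves \cite[Problem~5.4]{Miyaoka}; see \cite{LangerSurvey} for a survey. Mehta and Ramanathan \cite{MR} showed that Frobenius preserves semistability of all sheaves if $\mu_{\max}(\Omega_X)\le0$. On an arbitrary $X$, Shepherd-Barron \cite{SB} proved that a stable rank two bundle which is not projectively flat has strongly semistable reduction almost everywhere. Langer \cite{LangerNew} recently extended this to rank three, and to all ranks when the second symmetric power is stable.

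These two theorems leave out the flat bundles, and flat bundles are the source of the known difficulties. Brenner \cite{Brenner} found a unitary flat bundle on a curve with infinitely many reductions that are not strongly semistable, and the counterexamples in \cite[Section~11]{LangerNew} are built from it. In this paper we study the flat case. We obtain a complete answer to the uniform version of Miyaoka's problem, in which one asks for reductions that are good for all sheaves of a given rank at once. The answer depends only on the fundamental group.

Let $\Pi_r$ be the set of closed points $s\in S$ such that every semistable torsion-free sheaf of rank at most $r$ on $X_s$ is strongly semistable. We put no condition on the Chern classes, and the sheaves need not lift to characteristic zero.

A representation of a group is \emph{Lie irreducible} if it is irreducible on every subgroup of finite index. We call a group \emph{unitarily rigid} if, for every finite index subgroup $\Gamma$ and every $n$, there are only finitely many conjugacy classes of Lie irreducible representations $\Gamma\to\SU(n)$.

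\begin{theorem}\label{main}
The following conditions are equivalent:
\begin{enumerate}
\item $\pi_1^{\mathrm{top}}(X)$ is unitarily rigid;
\item for every $r$ there are a number field $K_r$ and a dense open subset $S_r\subset S$ such that $\Pi_r$ contains every closed point of $S_r$ whose residue characteristic splits completely in $K_r$;
\item for every $r$ the set $\Pi_r$ is Zariski dense in $S$.
\end{enumerate}
\end{theorem}

Thus there are only two possibilities. Either in each rank the good reductions occupy a set of characteristics of positive density, or in some fixed rank there are no good reductions at all after shrinking $S$.

\begin{corollary}\label{cor:Miyaoka}
Assume that $\pi_1^{\mathrm{top}}(X)$ is unitarily rigid. Then every semistable torsion-free sheaf on $X$ has a Zariski dense set of strongly semistable reductions. This applies if $\pi_1^{\mathrm{top}}(X)$ has Kazhdan's property~{\rm(T)}. It also applies if $X$ is a compact quotient of a bounded symmetric domain of rank at least two by a torsion-free irreducible lattice, or a smooth complete intersection of dimension at least two in such a quotient.
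\end{corollary}

Theorem~\ref{main} comes from a more precise statement on moduli spaces. Let $M=M_n(X)$ be the moduli space of semistable bundles of rank $n$ with trivial determinant and vanishing rational Chern classes. Its points correspond to conjugacy classes of representations $\pi_1^{\mathrm{top}}(X)\to\SU(n)$. We call an irreducible component of $M$ \emph{Lie irreducible} if one of its points is.

\begin{theorem}\label{main-components}
Let $Z$ be a Lie irreducible component of $M$.
\begin{enumerate}
\item If $Z$ is a single point $[E]$, then there is a number field $K$ such that $F^*E_s\simeq E_s$ for almost all $s$ whose residue characteristic splits completely in $K$.
\item If $\dim Z>0$, then for almost all $s$ the reduction $Z_s$ contains a bundle that is not strongly semistable.
\end{enumerate}
\end{theorem}

Here ``almost all'' refers to the closed points of a dense open subset of the base of a model. Part~(1) is a short deduction from the work of Esnault and Groechenig \cite{EG}, where the essential argument already appears. Part~(2) is the main new result of the paper. Lie irreducibility cannot be dropped from it, as an elliptic curve shows.

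On curves of genus at least two, Frobenius destabilized bundles have been known since Gieseker's paper \cite{Gieseker}, and they can be constructed inside Frobenius direct images of line bundles (see \cite{JRXY,LangePauly}). We know of no construction of this kind that produces bundles with vanishing Chern classes in a prescribed component when $d\ge2$, and our proof is indirect. It shows that Brenner's phenomenon occurs wherever Lie irreducible representations deform.

\begin{corollary}\label{cor:dense-bad}
Every positive-dimensional Lie irreducible component of $M$ contains a bundle whose reductions fail to be strongly semistable on a Zariski dense set.
\end{corollary}

Let us outline the proof of Theorem~\ref{main-components}(2). Suppose that all members of $Z_s$ are strongly semistable, and put $N=\dim Z$. Frobenius pullback then defines a finite map from $Z_s$ to the moduli space. Combining the Ogus--Vologodsky correspondence with complex Hodge theory, we show that its image is again the reduction of a Lie irreducible component (Proposition~\ref{prop:image}). For a suitable choice of $Z$ the map has degree at least $p^N$. So a general bundle in the image carries at least $p^N$ connections with zero $p$-curvature, counted with multiplicity. They lie in an affine space of dimension at most $N$, and they are cut out by equations of degree at most $p$. This is the case of equality in B\'ezout's theorem. It forces the $p$th power of every Higgs field on the bundle to be the $p$-curvature of a connection. The eigenbundles of the Higgs field then have degree zero, which contradicts Lie irreducibility.

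Several ingredients are borrowed. The comparison of theta bundles under Frobenius is standard on curves (see \cite{LangePauly}). So is the relation between the $p$-curvature and the $p$th power of a Higgs field (see \cite{LaszloPauly}). The use of the Ogus--Vologodsky correspondence to compare deformations follows \cite{EG}. To treat arbitrary Chern classes we use Shepherd-Barron's idea that a bounded discriminant divisible by $p^2$ must vanish. The bound comes from Grothendieck's lemma, which is applied to the second fundamental form in \cite[Section~10]{LangerNew} and here to higher derivatives.

We do not settle Miyaoka's problem in general. The bundle in Theorem~\ref{main-components}(2) depends on $s$, so it is not a counterexample. For an individual non-rigid flat bundle, for instance on a curve over a number field, the problem remains open.

\medskip

After the preliminaries in Section~1, we study flat connections in characteristic zero in Section~2. Sections~3 and~4 prove Theorem~\ref{main-components}(2), and Section~5 deals with rigid bundles. In Section~6 we pass to arbitrary Chern classes. Theorem~\ref{main} and the corollaries are deduced in Section~7.

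\subsection*{Notation}
For a torsion-free sheaf $E$ of rank $r$ we put $\Delta(E)=(2rc_2(E)-(r-1)c_1(E)^2)H^{d-2}\in\bZ$, and $\Delta(E)=0$ if $d=1$. We write $\cEnd_0$ for trace-free endomorphisms and $\Omega$ for the cotangent bundle. An \emph{$\SL$-connection} on a bundle with trivial determinant is a connection inducing the trivial one on the determinant. A \emph{cover} is a connected finite \'etale cover.

For a closed point $s\in S$ we let $k$ be an algebraic closure of $\kappa(s)$ and $p$ its characteristic. A subscript $s$ denotes the fiber over $k$. A prime denotes its Frobenius twist, which is the fiber for another embedding $\kappa(s)\to k$. In Sections~3 and~4, $F\colon X_s\to X'_s$ is the relative Frobenius morphism. Elsewhere $F$ is the absolute one. The distinction does not affect semistability.

\section{Preliminaries}

\subsection{Models}
We freely enlarge $R$ inside $\bC$. By Chevalley's theorem this affects neither the density of a set of closed points nor the validity of a statement for almost all $s$. So we may assume that $S$ is smooth over $\bZ$, that $\cH$ is relatively very ample, and that all residue characteristics exceed any given constant. We also use without comment that a constructible subset of an $S$-scheme of finite type which misses the generic fiber misses almost all fibers.

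\subsection{Semistable bundles with vanishing Chern classes}
On $X$, or on any geometric fiber of $\cX/S$, let $\cB_n$ be the class of semistable reflexive sheaves $E$ of rank $n$ with $\det E\simeq\cO$ and $\Delta(E)=0$. Over $\bC$ these are the iterated extensions of unitary flat bundles with trivial total determinant \cite[Theorem~2]{SimpsonHiggs}. In particular they are locally free. Such a bundle is \emph{Lie irreducible} if it is stable on every cover. Equivalently, it comes from a Lie irreducible unitary representation.

There are only countably many covers, and stability is an open condition. So if one point of an irreducible family of bundles in $\cB_n$ is Lie irreducible, then so is a very general point. The same holds for families of flat connections.

For $G\in\cB_n$ put
\[
Q_G=\{\theta\in H^0(X,\cEnd_0G\otimes\Omega):\theta\wedge\theta=0\}.
\]

\begin{lemma}\label{lem:canonical}
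Let $G\in\cB_n$ be a bundle on $X$. There is a flat $\SL$-connection $\nabla_0$ on $G$ whose semisimplification is the unitary connection on $\gr G$. Every section of $\cEnd G\otimes\Omega$ is $\nabla_0$-closed, and the set of flat $\SL$-connections on $G$ is $\nabla_0+Q_G$.
\end{lemma}

\begin{proof}
By \cite[Corollary~3.10]{SimpsonHiggs}, semistable Higgs bundles with vanishing Chern classes form a category equivalent to that of flat bundles. The object $(G,0)$ corresponds to a connection $\nabla_0$ on the same holomorphic bundle, with unitary graded pieces (see the remarks following loc.\ cit., and \cite{Deng}). Its determinant is a unitary connection on $\cO_X$, so it is trivial.

Comparing self-extensions in the two categories gives
\[
\dim H^1_{\mathrm{dR}}(X,\cEnd G)=h^1(\cEnd G)+h^0(\cEnd G\otimes\Omega).
\]
Hence the differential of the Hodge--de Rham spectral sequence vanishes on $H^0(\cEnd G\otimes\Omega)$. It follows that the curvature of $\nabla_0+\theta$ is $\theta\wedge\theta$.
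\end{proof}

\subsection{Moduli spaces}\label{subsec:moduli}
The class $\cB_n$ is bounded over $S$ by \cite[Theorem~4.4]{LangerAnnals}. Over $\bC$ it coincides with the class of Gieseker semistable sheaves with trivial determinant and the Hilbert polynomial of $\cO^n$, and the two notions of stability agree on it. After shrinking $S$, the same holds on all geometric fibers, and all members of $\cB_n$ are locally free.

By \cite{LangerDuke} there is a projective moduli scheme $\cM\to S$ with complex fiber $M$. Its geometric points are the S-equivalence classes in $\cB_n$. Over the stable locus a universal family exists \'etale locally. By Langton's theorem, a morphism from a smooth projective curve to a fiber of $\cM$ is induced by a family after a finite base change. We may assume that the irreducible components $Z$ of $M$ extend to $S$-flat closed subschemes $\cZ\subset\cM$, whose geometric fibers are integral and are exactly the components of the fibers of $\cM$. Strong semistability depends only on the S-equivalence class.

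Fix a smooth complete intersection curve $C\subset X$, with $C=X$ if $d=1$. Since $\pi_1(C)\to\pi_1(X)$ is surjective, restriction maps $M$ injectively to the moduli space of $C$. So the theta bundle of the latter \cite{DN} pulls back to an ample line bundle $\lambda$ on $M$. On a family $\cE$ it is the inverse determinant of cohomology of $\cE|_C$ twisted by a line bundle of degree $g(C)-1$. This description spreads out. By Grothendieck--Riemann--Roch, a family $\cE$ in $\cB_n$ on $X_s$, parametrized by a smooth projective curve $B$, satisfies
\begin{equation}\label{eq:lambda}
\deg_B\lambda=-\int_{C_s\times B}\ch_2(\cE).
\end{equation}
We put $\vol(Z)=\lambda^{\dim Z}\cdot Z$. This number is the same on all fibers of $\cZ$.

Stable Higgs bundles and stable flat bundles also have moduli schemes of finite type over $S$ \cite{SimpsonModuli,LangerLie}. They are the bases of $\PGL$-torsors of parameter schemes, so the completed local rings of their fibers pro-represent the deformation functors. We write $\MdR$ for the moduli space of irreducible flat $\SL_n$-connections on $X$, and we spread out its components as above.

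The Riemann--Hilbert correspondence identifies $\MdR$ analytically with the irreducible locus of the $\SL_n$-character variety $\MB$. Let
\[
\nu\colon M\longrightarrow\MB
\]
send $[G]$ to the unitary monodromy of $\gr G$. This map is injective and continuous, and it is real analytic on the stable locus. Indeed, $\MB$ is a closed subvariety of the character variety of $C$, where these are the usual properties of the Narasimhan--Seshadri correspondence \cite{NS}.

\subsection{Connections in positive characteristic}
We use the following facts from \cite[Section~5]{Katz}. The $p$-curvature $\psi(v)=\nabla_v^p-\nabla_{v^p}$ of a flat connection is $p$-linear in the vector field $v$, commutes with $\nabla$, and is compatible with pullback. Cartier descent says that $E\mapsto(F^*E,\can)$ is an equivalence onto the flat sheaves with zero $p$-curvature. For the relative Frobenius this holds over any base. In particular, $E$ is stable if and only if $(F^*E,\can)$ is stable as a flat sheaf. Finally, a bundle with a connection on a smooth projective curve has degree divisible by $p$.

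\section{Flat connections on the members of a component}

In this section we work over $\bC$. For a component $Z$ of $M$, let $Z^\circ$ be the set of stable points of $Z$ at which $M_{\mathrm{red}}$ is smooth. It is open in $M$, and it is dense in $Z$ if $Z$ is Lie irreducible.

\begin{lemma}\label{lem:span}
If $[G]\in Z^\circ$, then the linear span of $Q_G$ has dimension at most $\dim Z$.
\end{lemma}

\begin{proof}
Give $G$ its flat metric. By Hodge theory, taking adjoints defines a conjugate-linear isomorphism
\[
H^0(\cEnd_0G\otimes\Omega)\longrightarrow H^1(\cEnd_0G)=T_{[G]}M,\qquad\theta\longmapsto[\theta^*].
\]
For $\theta\in Q_G$ we have $\bar\partial\theta^*=0$ and $\theta^*\wedge\theta^*=0$. So $\bar\partial+t\theta^*$ is a holomorphic family of bundles with trivial determinant and Kodaira--Spencer class $[\theta^*]$. Its base is reduced, so $[\theta^*]$ lies in $T_{[G]}M_{\mathrm{red}}$. This space has dimension $\dim Z$.
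\end{proof}

We call $\theta\in Q_G$ \emph{nilpotent} if $\theta(v)^n=0$ for every tangent vector $v$.

\begin{lemma}\label{lem:eigen}
Let $G\in\cB_n$ be Lie irreducible, and assume that $\theta\in Q_G$ is not nilpotent. Then there are a smooth projective curve $D$, a morphism $g\colon D\to X$ and a form $\alpha\in H^0(D,\Omega_D)$ such that the kernel of
\[
(g^*\theta-\alpha)^n\colon g^*G\longrightarrow g^*G\otimes\Omega_D^{\otimes n}
\]
has negative degree.
\end{lemma}

\begin{proof}
Choose a smooth complete intersection curve tangent to a vector $v$ for which $\theta(v)$ is not nilpotent. Since $\theta$ is trace-free, its restriction to this curve has at least two distinct eigenvalues at the generic point. Let $D$ be the normalization of a component of the spectral curve, and let $\alpha$ be the tautological form. The kernel is then a nonzero proper subbundle of $g^*G$. The image of $\pi_1(D)$ has finite index in $\pi_1(X)$, so $g^*G$ is stable of degree zero.
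\end{proof}

The next proposition will be used to recognize the image of Frobenius pullback as a component of $M$.

\begin{proposition}\label{prop:recognition}
Let $W$ be a component of $\MdR$ containing a Lie irreducible connection. Let $Y\subset M$ be the closure of the set of classes $[G]$ with $(G,\nabla)\in W$ and $G$ semistable. Assume that $Y\neq\emptyset$ and that
\[
\dim W\le2N\le2\dim Y.
\]
Then $Y$ is a Lie irreducible component of $M$ of dimension $N$.
\end{proposition}

\begin{proof}
Since semistability is open, $Y$ is irreducible. For a closed subvariety $Y_1\subset M$, let $\widehat Y_1$ be the Zariski closure of $\nu(Y_1)$ in $\MB$. We have
\begin{equation}\label{eq:totally-real}
\dim\widehat Y_1\ge2\dim Y_1.
\end{equation}
Indeed, passing to the conjugate dual representation is a real structure on $\MB$ which fixes $\nu(Y_1)$ pointwise. The real points of $\widehat Y_1$ form a semialgebraic set of dimension at most $\dim\widehat Y_1$, and $Y_1$ maps into this set continuously and injectively.

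Let $W_{\mathrm B}$ be the component of $\MB$ corresponding to $W$. Take $(G,\nabla)\in W$ with $G$ semistable, lying on no other component. By Lemma~\ref{lem:canonical} we have $\nabla=\nabla_0+\theta$ with $\theta\in Q_G$, and all the connections $\nabla_0+t\theta$ are flat. They lie in $W$ for $t$ near $1$, so their monodromy lies in $W_{\mathrm B}$ for all $t\in\bC$. At $t=0$ we get $\nu([G])\in W_{\mathrm B}$. By continuity, $\widehat Y\subset W_{\mathrm B}$.

Now \eqref{eq:totally-real} and the assumption give $\widehat Y=W_{\mathrm B}$ and $\dim Y=N$. Reducibility on a given cover is a Zariski closed condition on $\MB$, and it does not hold on all of $W_{\mathrm B}$. So it does not hold on all of $\nu(Y)$. Hence a very general point of $Y$ is Lie irreducible.

Let $Y_1$ be a component of $M$ containing $Y$. The manifold $Y_1^\circ$ is connected and dense in $Y_1$, and $\nu$ is real analytic on it. So $\widehat Y_1$ is irreducible. It contains the component $W_{\mathrm B}$, and hence equals it. By \eqref{eq:totally-real} we get $\dim Y_1\le N$, so $Y_1=Y$.
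\end{proof}

\section{Frobenius pullback on a component without base points}

We call a component $Z$ of $M$ \emph{exceptional} if it is Lie irreducible, $\dim Z>0$, and all members of $Z_s$ are strongly semistable for a dense set of closed points $s$. Theorem~\ref{main-components}(2) says that no component is exceptional. In this section we show that Frobenius pullback would map each exceptional component onto another one.

\begin{lemma}\label{lem:finite}
Let $Z$ be a component of $M$. Assume that $Z_s$ has a stable point and that all its members are strongly semistable. Then $E\mapsto F^*E$ defines a finite morphism $V$ from the normalization of $Z'_s$ to $M_s$, and $V^*\lambda\equiv p\lambda$.
\end{lemma}

\begin{proof}
The Frobenius pullback of a family of members of $Z_s'$ is a family in $\cB_n$. Applying this to a degeneration of $E$ to $\gr E$ over $\bA^1$, we see that $[F^*E]$ depends only on $[E]$. The local universal families give a morphism from the stable locus of $Z_s'$ to $M_s$. Let $\Gamma\subset Z'_s\times M_s$ be the closure of its graph.

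Every point of $\Gamma$ lies on a curve meeting the graph, and such a curve carries a family after a finite base change. So every point of $\Gamma$ has the form $([E],[F^*E])$. Therefore $\Gamma\to Z_s'$ is finite and birational, and we obtain the morphism $V$.

For a curve $B$, the morphism $C_s\times B\to C'_s\times B$ has degree $p$. Thus \eqref{eq:lambda} shows that $V^*\lambda$ and $p\lambda$ have the same degree on every curve. In particular $V^*\lambda$ is ample, and $V$ is finite.
\end{proof}

\begin{lemma}\label{lem:OV}
Let $Z$ be a Lie irreducible component of $M$, and let $W$ be a component of $\MdR$. Assume that, for a dense set of $s$, we have $(F^*E,\can)\in W_s$ for all stable $E\in Z'_s$. Then $W$ contains a Lie irreducible connection, and $\dim W\le2\dim Z$.
\end{lemma}

\begin{proof}
Suppose that $W$ contains no Lie irreducible connection. Then all its members become reducible on a single cover $X_1\to X$. For almost all $s$, no member of $W_s$ is then stable as a flat bundle on $X_{1,s}$. But for almost all $s$ a general $E\in Z'_s$ is stable on $X'_{1,s}$. This contradicts Cartier descent.

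Put $N=\dim Z$, $w=\dim W$ and $q=h^1(\cO_X)$. For a stable Higgs or flat bundle $x$, let $(R_x,\mathfrak m)$ be its deformation ring, with no condition on the determinant. Let $\ell_j(x)$ be the length of $R_x/\mathfrak m^j$.

Fix $[E_0]\in Z^\circ$. The Higgs bundles near $(E_0,0)$ have the form $(E\otimes L,\theta+\omega)$, where $[E]\in Z^\circ$, $L\in\operatorname{Pic}^0X$, $\theta\in Q_E$ and $\omega\in H^0(\Omega)$. By Lemma~\ref{lem:span}, $\dim R_{(E_0,0)}\le2N+2q$. Suppose that $w>2N$. Then we can fix $j$ such that
\begin{equation}\label{eq:HS}
\ell_j(E,0)<\binom{w+2q+j-1}{w+2q}
\end{equation}
for $E=E_0$. The function $\ell_j$ is the fiber dimension of a sheaf of principal parts on the relative moduli scheme, so it is upper semicontinuous. Hence for almost all $s$ the inequality \eqref{eq:HS} holds for a general $E\in Z'_s$.

Tensoring members of $W$ with rank one connections gives a quasi-finite map to the moduli space of flat bundles, over $\bC$ and hence for almost all $s$. So for $s$ as in the hypothesis, outside a proper closed subset, the deformation ring of $(F^*E,\can)$ has dimension at least $w+2q$. Therefore $\ell_j(F^*E,\can)$ is at least the right hand side of \eqref{eq:HS}.

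On the other hand, $X'_s$ lifts modulo $p^2$, because $S$ is smooth over $\bZ$. By \cite[Theorem~2.8]{OV}, Higgs modules on $X'_s$ that are nilpotent of level less than $p$ are equivalent to flat modules on $X_s$ whose $p$-curvature is nilpotent of level less than $p$. The equivalence is exact and $k$-linear, it sends $(E,0)$ to $(F^*E,\can)$, and locally it acts on underlying modules as $F^*$. Consider deformations over an Artin local $k$-algebra whose maximal ideal has zero $j$th power, where $j<p$. The Higgs field of a deformation of $(E,0)$ vanishes modulo the maximal ideal, and so does the $p$-curvature of a deformation of $(F^*E,\can)$. So the equivalence identifies the two deformation functors on such algebras. This gives $\ell_j(F^*E,\can)=\ell_j(E,0)$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:image}
Let $Z$ be an exceptional component of dimension $N$. Then there is an exceptional component $Y$ of dimension $N$ such that, for a dense set of $s$, the morphism $V$ of Lemma~\ref{lem:finite} is defined, has image $Y_s$, and has degree
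\[
p^N\vol(Z)/\vol(Y)
\]
over $Y_s$.
\end{proposition}

\begin{proof}
Take $s$ such that all members of $Z_s$ are strongly semistable. The map $E\mapsto(F^*E,\can)$ sends the stable locus of $Z_s'$, which is irreducible, into $W_s$ for some component $W$ of $\MdR$. There are finitely many components, so a single $W$ serves for a dense set of $s$. By Lemma~\ref{lem:OV}, it contains a Lie irreducible connection and $\dim W\le2N$.

Define $Y$ as in Proposition~\ref{prop:recognition}. For almost all $s$, if the underlying bundle of a member of $W_s$ belongs to $\cB_n$, then its class lies in $Y_s$. So the image of $V$ lies in $Y_s$. As $V$ is finite, $Y$ is nonempty and $\dim Y\ge N$. By Proposition~\ref{prop:recognition}, $Y$ is a Lie irreducible component of dimension $N$. Hence the image of $V$ is all of $Y_s$.

Every member of $Y_s$ is thus S-equivalent to the Frobenius pullback of a strongly semistable bundle. So $Y$ is exceptional. The formula for the degree follows from $V^*\lambda\equiv p\lambda$.
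\end{proof}

\section{The theorem on non-rigid components}

\subsection{Equality in B\'ezout's theorem}

\begin{lemma}\label{lem:Bezout}
Let $N\ge1$ and $m\ge2$. Let $A$ be an affine space of dimension $a\le N$ over an algebraically closed field, and let $\cL$ be a vector space of polynomials of degree at most $m$ on $A$. Assume that the zero scheme of $\cL$ contains a finite subscheme $\Phi$ of length at least $m^N$, supported at isolated points of the zero scheme. Then $a=N$, and $\cL$ has a basis $f_1,\dots,f_N$ whose homogeneous parts of degree $m$ have no common nontrivial zero.
\end{lemma}

\begin{proof}
Choose general elements $f_1,\dots,f_a\in\cL$. They form a system of parameters at each point of $\Phi$. Homogenize them to forms of degree $m$ on $\bP^a$. The intersection number $m^a$ is a sum of positive contributions, with at least one for each irreducible component of the intersection, and an isolated point contributes its length \cite[Section~12.3]{Fulton}. The points of $\Phi$ contribute at least $m^N$. Hence $a=N$, and the intersection in $\bP^N$ equals $\Phi$ as a scheme. In particular it has no points at infinity.

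The homogeneous ideal of this complete intersection is saturated. Every $f\in\cL$ vanishes on $\Phi$, so its homogenization lies in the degree $m$ part of the ideal. This part is spanned by the $f_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{main-components}(2)}
Suppose that exceptional components exist. Choose one, $Z$, with $\vol(Z)$ maximal, and put $N=\dim Z$. Let $Y$ be given by Proposition~\ref{prop:image}. Then for a dense set of $s$ the morphism $V$ has degree at least $p^N$ over $Y_s$.

\medskip
\emph{Step 1. Spreading out the generic member of $Y$.}
A complex point of $Y$ which is generic over $R$ lies in $Y^\circ$ and is Lie irreducible. Apply Lemmas~\ref{lem:canonical}, \ref{lem:span} and~\ref{lem:eigen} to the corresponding bundle. This bundle and the affine span of its flat $\SL$-connections are defined over a finite extension of the function field of $\cY$. So there are an integer $b$, an integral scheme $\cT$ \'etale over $\cY$, a universal family of stable bundles $G_t$ over $\cT$, and a family of affine spaces $A_t$ of $\SL$-connections on $G_t$, with the following properties at every geometric point $t$ of $\cT$.
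\begin{enumerate}[(a)]
\item We have $\dim A_t\le N$, and $A_t$ contains every flat $\SL$-connection on $G_t$.
\item If $\dim A_t>0$, then the direction space of $A_t$ contains an element $\theta\ne0$ with $\theta\wedge\theta=0$ for which one of the following holds. Either $\theta$ is nilpotent, or there are a smooth projective curve $g\colon D\to X_t$ and a one-form $\alpha$ on $D$ with
\[
-b\le\deg\ker(g^*\theta-\alpha)^n<0.
\]
\end{enumerate}
Fix $s$ in our dense set with $\cT_s\ne\emptyset$ and $p>\max(2,n,b)$.

\medskip
\emph{Step 2. The generic fiber of $V$ as a scheme of connections.}
Let $K$ be a separable closure of $k(Y_s)$. The point $\Spec K\to Y_s$ lifts to $\cT_s$, and gives a bundle $G$ and an affine space $A$ over $K$. Put
\[
\Phi=\Spec\bigl(k(Z_s')\otimes_{k(Y_s)}K\bigr)=\coprod_i\Spec L_i.
\]
The $L_i$ are separably closed fields, and $\Phi$ has degree $\deg V\ge p^N$ over $K$. It is the fiber over $[G]$ of the stable locus of $Z'_s\otimes_kK$. In particular, $\Phi\to M'_s\otimes_kK$ is a closed immersion.

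Over $L_i$ there is a bundle $E_i$ representing the generic point of $Z'_s$. The bundles $F^*E_i$ and $G_{L_i}$ define the same stable point. So they are isomorphic over the algebraic closure, and hence over $L_i$. By~(a), $\can$ defines an $L_i$-point of $A$. We obtain a $K$-morphism $\Phi\to A$.

Let $\Phi_0\subset A$ be its image, with the reduced structure. The tautological connection over $\Phi_0$ is flat and has zero $p$-curvature. Cartier descent gives a morphism $\Phi_0\to M'_s\otimes_kK$, through which the closed immersion of $\Phi$ factors. Therefore $\Phi\to A$ is a closed immersion. From now on we extend scalars to $\bar K$, keeping the same notation.

\medskip
\emph{Step 3. The equations.}
Let $\partial_1,\dots,\partial_d$ be the derivations dual to a separating transcendence basis of $k(X_s)$. They commute and satisfy $\partial_i^p=0$. Let $\eta$ be the generic point of $X_s\otimes\bar K$. For $\nabla\in A$ consider
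\[
c(\nabla)=\bigl([\nabla_{\partial_i},\nabla_{\partial_j}]\bigr)_{i,j},
\qquad
\psi(\nabla)=\bigl(\nabla_{\partial_i}^p\bigr)_i.
\]
These are tuples of elements of $\End(G_\eta)$. As functions of $\nabla$ they are polynomial maps to $\bar K$-vector spaces, of degrees at most $2$ and $p$. The homogeneous part of degree $p$ of $\psi$ is
\[
\theta\longmapsto\theta^{[p]}:=\bigl(\theta(\partial_i)^p\bigr)_i.
\]
Let $\cL$ be the span of the coordinates of $c$ and $\psi$. Its zeros are the flat connections in $A$ with zero $p$-curvature, and its zero scheme contains $\Phi$.

The points of $\Phi$ are isolated zeros. To see this, let $B$ be an integral curve of zeros through one of them. Cartier descent gives a family of stable bundles $E_x\in\cB_n$, $x\in B$, with $F^*E_x\simeq G$. One of them lies over the generic point of the component $Z'_s$, so all of them lie in $Z'_s$. Since $V$ is finite, they are all isomorphic. The connections in $B$ are then conjugate under $\operatorname{Aut}G=\bar K^*$, so they are equal. This is absurd.

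Lemma~\ref{lem:Bezout} now applies with $m=p$. So $\dim A=N$, and $\cL$ has a basis $f_1,\dots,f_N$ whose leading forms $\bar f_j$ of degree $p$ have no common nontrivial zero. In particular,
\[
f=(f_1,\dots,f_N)\colon A\longrightarrow\bA^N
\]
is finite and surjective, and every nonzero element of $\cL$ has degree $p$. As $p>2$, we get $c=0$, so all connections in $A$ are flat. The coordinates of $\psi$ therefore span $\cL$, and
\[
\psi(\nabla)=\sum_{j=1}^Nf_j(\nabla)u_j,
\qquad
\theta^{[p]}=\sum_{j=1}^N\bar f_j(\theta)u_j
\]
for some linearly independent vectors $u_1,\dots,u_N$.

\medskip
\emph{Step 4. The contradiction.}
Take $\theta$ as in~(b). Some $\bar f_j(\theta)$ is nonzero, so $\theta^{[p]}\ne0$. As $p>n$, the field $\theta$ is not nilpotent. So~(b) provides $D$, $g$ and $\alpha$. Put $J=\ker(g^*\theta-\alpha)^n$.

Since $f$ is surjective, there is $\nabla\in A$ with $f_j(\nabla)=\bar f_j(\theta)$ for all $j$. Then $\psi(\nabla)=\theta^{[p]}$. The endomorphisms $\theta(v)$ commute, so $\theta(v)^p$ is $p$-linear in $v$. Hence the $p$-curvature of $\nabla$ is $v\mapsto\theta(v)^p$, and the same relation holds between $g^*\nabla$ and $g^*\theta$.

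For a local generator $v$ of $T_D$, the subbundle $J$ is the kernel of
\[
\bigl(g^*\theta(v)-\alpha(v)\bigr)^p=g^*\theta(v)^p-\alpha(v)^p.
\]
This endomorphism commutes with $g^*\nabla$. So $J$ inherits a connection, and $p$ divides $\deg J$. This contradicts $-p<-b\le\deg J<0$. \qed

\section{Rigid bundles}

We recall the notions of Lan, Sheng and Zuo \cite{LSZ}. Let $k_0$ be a finite field containing $\bF_{p^f}$. Let $\Lambda$ be its ring of Witt vectors, with fraction field $K_0$, and fix a morphism $\Spec\Lambda\to S$. A Higgs--de Rham flow of period $f$ on $\cX_\Lambda$ consists of graded Higgs bundles $(E_i,\theta_i)$ and filtered flat bundles $H_i$, indexed by $i\in\bZ/f$. Here $H_i$ is the inverse Cartier transform of $(E_i,\theta_i)$, and $\gr H_i\simeq(E_{i+1},\theta_{i+1})$. If $\theta_i=0$, then $H_i$ reduces modulo $p$ to $(F^*E_i,\can)$.

For large $p$, the sum $\bigoplus H_i$ is a Fontaine module with an action of $\bZ_{p^f}$, whose eigenspaces are the $H_i$. By \cite[Theorem~2.6]{Faltings} it corresponds to a crystalline representation
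\[
\rho\colon\pi_1^{\text{\'et}}(\cX_{K_0})\longrightarrow\GL_n(\bZ_{p^f}).
\]
We normalize the correspondence to be covariant, so that $D_{\mathrm{dR}}(\rho)=\bigoplus H_{i,K_0}$. Replacing $\rho$ by its conjugate $\rho^\sigma$ under the Frobenius automorphism of $\bZ_{p^f}$ shifts the indexing of the eigenspaces by one.

\begin{theorem}[{Esnault--Groechenig \cite[Sections~4 and~5]{EG}; see also \cite{EsnaultBook}}]\label{thm:EG}
Let $E\in\cB_n$ be a stable bundle on $X$. Assume that $(E,0)$ is an isolated point of the moduli space of trace-free Higgs bundles with trivial determinant. Then, for a suitable model, every closed point $s$ has a lift $\Spec\Lambda\to S$ as above with the following properties. The Higgs bundle $(E_\Lambda,0)$ is the term $(E_0,\theta_0)$ of a periodic flow whose terms have trivial determinant and are stable modulo $p$. The restriction of $\rho$ to the geometric fundamental group is absolutely irreducible and rigid.
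\end{theorem}

The idea that split primes give period one is used in \cite{EG} to show that rigid connections with vanishing $p$-curvatures are unitary. We give the argument in the form that we need.

\begin{proof}[Proof of Theorem~\ref{main-components}(1)]
By Lemma~\ref{lem:span} we have $Q_E=0$, so Theorem~\ref{thm:EG} applies to $E$. The scheme $\MB$ is of finite type over $\bQ$. Let $K$ be a Galois number field over which all its isolated points are defined. Take $s$ whose characteristic $p$ is large and splits completely in $K$.

The determinant of the Fontaine module is constant, so $\det\rho$ is geometrically trivial. The geometric fundamental group is the profinite completion of $\pi_1^{\mathrm{top}}(X)$. So $\rho$ gives an isolated point of $\MB$, and its traces on $\pi_1^{\mathrm{top}}(X)$ lie in $\bQ_p$. Hence $\rho$ and $\rho^\sigma$ are geometrically isomorphic after inverting $p$. By Schur's lemma,
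\[
\rho^\sigma[1/p]\simeq\rho[1/p]\otimes\chi
\]
for a character $\chi$ of the Galois group of $K_0$. It is de Rham, being a summand of a stalk of $(\rho^\vee\otimes\rho^\sigma)[1/p]$.

Apply $D_{\mathrm{dR}}$, which is a tensor functor on de Rham local systems \cite{LiuZhu}, and take eigenspaces. We find that the filtered flat bundles $H_{i,K_0}$ are all isomorphic, up to a shift of the filtration. So the Higgs bundles $(E_1,\theta_1)$ and $(E_0,0)$ are isomorphic over $K_0$. Rescale an isomorphism so that it is integral and nonzero modulo $p$. Its reduction is an isomorphism, since both reductions are stable.

Thus $\gr(F^*E_s)\simeq E_s$. As $E_s$ is indecomposable, the filtration has only one step, and $F^*E_s\simeq E_s$.
\end{proof}

\begin{proposition}\label{prop:all-flat}
Assume that $\pi_1^{\mathrm{top}}(X)$ is unitarily rigid. For every $n$ there is a number field $K$ such that, for almost all $s$ whose characteristic splits completely in $K$, every bundle in $\cB_n$ on $X_s$ is strongly semistable.
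\end{proposition}

\begin{proof}
All these bundles occur at closed points of one family in $\cB_n$, parametrized by an $S$-scheme $T$ of finite type. We use noetherian induction on $T$, shrinking $S$ and enlarging $K$ finitely many times. So it suffices to treat a dense open subset of an integral $T$ dominating $S$. Embed the function field of $T$ in $\bC$ over $R$. This gives a bundle $B\in\cB_n$ on $X$.

Pass to the cover on which the closure of the monodromy group of $\gr B$ is connected. There all the irreducible constituents are Lie irreducible. On a further cover $X_1$ their determinant characters have free abelian images, so they admit roots of every order. Thus on $X_1$ the bundle $B$ is an iterated extension of bundles $L_i\otimes U_i$. Here $L_i$ is a flat line bundle, and $U_i$ is Lie irreducible with trivial determinant.

Each $U_i$ is an isolated point of its moduli space. Otherwise a component through it would contain uncountably many Lie irreducible points. By Theorem~\ref{main-components}(1), the reductions of the $U_i$ are strongly semistable at almost all points whose characteristic splits completely in a suitable number field.

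Spread out these data over a finitely generated subring of $\bC$. Its spectrum maps onto a set containing a dense open subset of $T$. Strong semistability is preserved by twists and by extensions of equal slope, and it descends along covers. This proves the assertion on that open subset.
\end{proof}

\section{Sheaves with arbitrary Chern classes}

We need two standard results. First, the tensor product of semistable torsion-free sheaves of ranks $a$ and $b$ is semistable modulo torsion if $p>a+b-2$ (see \cite{IMP} and \cite[Corollary~1.3]{LangerRestriction}). So in bounded rank and large characteristic, reflexive exterior powers and endomorphism sheaves of semistable sheaves are semistable. Second, Grothendieck's lemma \cite[\S2]{FGA} says that the torsion-free quotients of the fibers of a fixed coherent sheaf on $\cX$, with degree bounded above, form a bounded family over $S$.

\begin{proposition}\label{prop:reduction}
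Fix $r$. The following holds for almost all $s$. If $X_s$ carries a semistable torsion-free sheaf $E$ of rank at most $r$ such that $F^*E$ is not semistable, then it carries such a sheaf in $\cB_n$ for some $n\le4^r$.
\end{proposition}

\begin{proof}
All constants below are independent of $s$ and $E$, and $p$ is large compared with them. Choose $c>0$ such that $T_{\cX/S}(c)$ is relatively globally generated. Write $T=T_{X_s}$ and $h=H^d$.

Let $a$ be the rank of the maximal destabilizing subsheaf of $F^*E$, and let $L$ be its determinant. The sheaf $P=(\bigwedge^aE)^{**}$ is semistable of rank $m\le2^r$, and
\[
L\subset F^*P,\qquad\mu(L)>\mu(F^*P).
\]
By Cartier descent, no nonzero proper term $P_i$ of the Harder--Narasimhan filtration of $F^*P$ is $\can$-invariant. So there are nonzero maps $P_i(-c)\to F^*P/P_i$, and consecutive slopes differ by at most $ch$. It follows that every subsheaf of $F^*P\otimes L^{-1}$ has degree at most $c_0:=4^rch$.

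\medskip
\emph{Step 1. The flat subsheaf generated by $L$.}
Put $G_{-1}=0$ and $G_0=L$. Let $G_{i+1}\subset F^*P$ be generated by $G_i$ and the covariant derivatives of its sections. The connection induces $\cO$-linear surjections
\[
T\otimes(G_i/G_{i-1})\longrightarrow G_{i+1}/G_i.
\]
Hence $G_i/G_{i-1}$ is torsion for $i\ge m$, and $(G_i/G_{i-1})\otimes L^{-1}(ic)$ is globally generated for all $i$. This gives the lower bound in
\begin{equation}\label{eq:degree-bounds}
-c_0\le\deg(G_i\otimes L^{-1})\le c_0.
\end{equation}
For $i\ge m$ the degree increases from $G_i$ to $G_{i+1}$ unless these sheaves agree in codimension one. So they do agree in codimension one for some $i=j\le m+2c_0$. Then $G=G_j^{**}\subset F^*P$ is $\can$-invariant. By Cartier descent, $G=F^*P_0$ for a reflexive subsheaf $P_0\subset P$.

\medskip
\emph{Step 2. Boundedness.}
Let $\mathscr D^{\le j}$ be the sheaf of differential operators of order at most $j<p$. The sheaf $G_j\otimes L^{-1}$ is a torsion-free quotient of $L^{-1}\otimes\mathscr D^{\le j}\otimes L$. The latter is an iterated extension of the bundles $\Sym^iT$ with $i\le j$. So its regularity is bounded independently of $L$, and it is a quotient of a fixed sheaf $\cO(-l)^{\oplus e}$. By \eqref{eq:degree-bounds} and Grothendieck's lemma, the sheaves $G_j\otimes L^{-1}$ form a bounded family. So do their reflexive hulls. Hence $|\Delta(G)|$ is bounded.

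\medskip
\emph{Step 3. Descent.}
Since $\Delta(G)=p^2\Delta(P_0)$, we get $\Delta(P_0)=0$. Moreover, by \eqref{eq:degree-bounds},
\[
0\le p\bigl(\mu(P)-\mu(P_0)\bigr)=\mu(F^*P)-\mu(G)<\mu(L)-\mu(G)\le c_0.
\]
The difference $\mu(P)-\mu(P_0)$ is either zero or at least $1/m^2$. So it is zero. Therefore $P_0$ is semistable, and $\mu(L)>\mu(G)$.

The sheaf $B=\cEnd P_0$ is reflexive and semistable, with trivial determinant and $\Delta(B)=0$. Its rank is at most $4^r$. Finally, $F^*B=\cEnd G$ contains $G^*\otimes L$, which has positive slope.
\end{proof}

\section{Proofs of the main theorem and its corollaries}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (1). Let $K_r$ be the compositum of the fields given by Proposition~\ref{prop:all-flat} for $n\le4^r$. If $s\notin\Pi_r$, then some semistable sheaf of rank at most $r$ on $X_s$ has an unstable first Frobenius pullback. For almost all such $s$, Proposition~\ref{prop:reduction} gives a member of $\cB_n$ with $n\le4^r$ that is not strongly semistable. So, outside a proper closed subset of $S$, the characteristic of $s$ does not split completely in $K_r$. This proves~(2).

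A dense open subset of $S$ has closed points of every large characteristic, and infinitely many primes split completely in $K_r$. So (2) implies~(3).

Suppose that (1) fails. Then for some cover $\pi\colon X_1\to X$ and some $n$, the space $M_n(X_1)$ has infinitely many Lie irreducible points. So it has a positive-dimensional Lie irreducible component. By Theorem~\ref{main-components}(2), for almost all $s$ there is a bundle $E\in\cB_n$ on $X_{1,s}$ which is not strongly semistable.

Pullback along a cover preserves and detects semistability. On a Galois closure, $\pi_*E$ becomes a direct sum of pullbacks of $E$, so it is semistable. It is not strongly semistable, because $E$ is a direct summand of $\pi^*\pi_*E$. Hence $\Pi_r$ is not dense for $r=n\deg\pi$, and (3) fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Miyaoka}]
Choose a model over which the sheaf is defined. Almost all its reductions are semistable, so the first assertion follows from Theorem~\ref{main}.

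Let $\Gamma$ be a finitely generated group with $H^1(\Gamma,U)=0$ for every finite-dimensional unitary representation $U$. By Shapiro's lemma, every finite index subgroup $\Gamma_1$ has the same property. By Weil's criterion \cite{Weil}, all conjugacy classes in the compact space $\operatorname{Hom}(\Gamma_1,\SU(n))$ are open. So there are finitely many, and $\Gamma$ is unitarily rigid.

This vanishing holds for groups with property~(T) \cite[Theorem~2.12.4]{BHV}. It also holds for irreducible lattices in semisimple groups of real rank at least two \cite[Chapter~IX, \S6]{Margulis}. The case of complete intersections follows from the Lefschetz theorem on fundamental groups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense-bad}]
Let $Z$ be the component. Choose a family over an $S$-scheme $T$ of finite type whose classifying morphism maps $T$ onto $\cZ$. Let $\Sigma\subset T$ be the set of closed points at which the bundle is not strongly semistable. By Theorem~\ref{main-components}(2), some irreducible component $T_1$ of the closure of $\Sigma$ dominates $S$. The set $\Sigma\cap T_1$ is dense in $T_1$. An embedding of the function field of $T_1$ in $\bC$ over $R$ gives the required bundle.
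\end{proof}

\end{document}
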